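\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\bS}{\mathbb S}
\newcommand{\bV}{\mathbb V}
\newcommand{\bB}{\mathbb B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fK}{\mathfrak K}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\sX}{\mathsf X}
\newcommand{\sL}{\mathsf L}
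\newcommand{\hh}{\mathsf h}
\newcommand{\tY}{\widetilde Y}
\newcommand{\tu}{\tilde u}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}

\title[Convergence for Non-Compact Targets]{On the Convergence of Gromov--Witten Potentials for Non-Compact and Landau--Ginzburg Targets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Coates and Iritani proved that the Gromov--Witten potentials of a smooth projective variety converge in all genera if its quantum cohomology is convergent and generically semisimple. We prove convergence without these hypotheses and without compactness. The target is a smooth orbifold, possibly with a superpotential and a torus action, and the insertions need not be algebraic. The domain of convergence is independent of the genus, and on it the genus-$g$ potential is at most $C^{g+1}(2g)!$. We deduce convergence for gauged linear sigma models with a good lift, for the equivariant theory of semi-projective varieties with compact fixed locus, and for total spaces of arbitrary vector bundles over projective orbifolds.
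\end{abstract}
\maketitle

\section{Introduction}

The genus-$g$ descendant potential $\cF^g$ of a smooth projective variety is a power series in Novikov variables and in variables $t^\alpha_k$, $k\ge0$. Following Coates and Iritani \cite{CI}, call the total descendant potential $\exp\sum_g\hbar^{g-1}\cF^g$ \emph{NF-convergent} if all the $\cF^g$ converge absolutely and uniformly on a single polydisc
\begin{equation}\label{eq:disc}
|t_k^\alpha|<\epsilon\,\frac{k!}{C^k},\qquad |Q^\beta|\le\epsilon^{d(\beta)},
\end{equation}
where $d(\beta)$ is the degree of the class $\beta$. Their main theorem \cite[Theorem 1.1]{CI} establishes this when quantum cohomology is convergent and generically semisimple.

Convergence is a prerequisite for the conjectures that compare potentials across a wall by analytic continuation. The spaces on the two sides of such a wall are often not compact, and their invariants are then defined using a superpotential or a torus action. We prove convergence in both situations.

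A \emph{Landau--Ginzburg target} is, roughly, a smooth quasi-projective orbifold $\cY$ with a $\C^\times$-action and a function $w$ of weight one whose critical locus is compact and fixed; see Definition~\ref{def:target}. Its \emph{insertions}, defined in \S\ref{sec:inv}, may be broad or narrow, and need not be algebraic classes.

\begin{theorem}\label{thm:main}
For every Landau--Ginzburg target and every finite set of insertions, the total descendant and ancestor potentials are NF-convergent. On a polydisc \eqref{eq:disc} the genus-$g$ potentials are bounded by $C^{g+1}(2g)!$.
\end{theorem}

Projective orbifolds, with $w=0$, form one extreme case, so the theorem contains \cite[Theorem 1.1]{CI}. FJRW theory is the other extreme. Our concern is the general case, in which the curve moves in a base and carries spin fields at the same time.

\begin{corollary}\label{cor:glsm}
The conclusions of Theorem~\ref{thm:main} hold for the $\infty$-stable theory of every gauged linear sigma model \cite{FJR}, abelian or not, in every phase that has a good lift and a compact critical locus.
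\end{corollary}

\begin{proof}
Let $V$ be the matter representation, $G$ the gauge group, and $\hat G$ the group generated by $G$ and the R-symmetry. For a good lift, the semistable loci of $G$ and $\hat G$ coincide. Thus $V^{ss}$ is affine over $V/\!\!/\hat G$, which is affine over a projective space. So Definition~\ref{def:target} is satisfied.
\end{proof}

In the presence of a torus $T$, the critical locus need not be compact; see \S\ref{sec:T}.

\begin{theorem}\label{thm:equiv}
Consider an equivariant Landau--Ginzburg target, a finite set of $T$-fixed insertions, and equivariant parameters in a compact set. The total ancestor potential is NF-convergent. The descendant potentials of all genera converge absolutely and uniformly on one polydisc $|t^\alpha_k|<\epsilon/C^k$, $|Q^\beta|\le\epsilon^{d(\beta)}$. In both cases the genus-$g$ potential is bounded by $C^{g+1}(2g)!$.
\end{theorem}

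\begin{corollary}\label{cor:equiv}
Let $X$ be a smooth variety, projective over an affine variety, with a $T$-action whose fixed locus is compact. The conclusions of Theorem~\ref{thm:equiv} hold for the equivariant Gromov--Witten potentials of $X$, on compact subsets of the complement of finitely many hyperplanes in $\operatorname{Lie}T$. If $X$ is projective, no hyperplanes need be removed.
\end{corollary}

This applies, for instance, to Nakajima quiver varieties with a conical torus action. The next result extends \cite[Corollary 1.3]{CI}, which treats sums of negative line bundles over toric varieties.

\begin{theorem}\label{thm:bundle}
Let $F$ be any vector bundle on a smooth projective orbifold. The conclusions of Theorem~\ref{thm:main} hold for the Gromov--Witten theories twisted by the $\C^\times$-equivariant Euler class of $F$ and by its inverse, locally uniformly in the parameter $\lambda\ne0$. The second of these is the theory of the total space of $F$.
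\end{theorem}

The factor $(2g)!$ is optimal: for a point, apply Cauchy's inequality to $\langle\psi^{3g-2}\rangle_g=1/(24^gg!)$. The factor $k!$ cannot be restored for descendants in Theorem~\ref{thm:equiv}: for $\PP^1$ one has $\langle\psi^k\rangle_{0,1,1}=\pm2\lambda^{k-1}$ when $k$ is odd. We do not determine the maximal domain of convergence, and we do not prove analytic continuation across walls.

We now discuss earlier work. Convergence has been obtained from quantum Lefschetz by Iritani \cite{Ir1}, from semisimplicity by Cotti \cite{Co}, for complete intersections in genus zero and projective spaces in all genera by Zinger \cite{Zi1,Zi2}, and for flag varieties by Li--Liu--Yu--Zhang \cite{LLYZ}. The closest equivariant results are due to Milanov \cite{Mi} in genus zero and to Iritani \cite{Ir2} in each genus. They concern projective varieties with isolated fixed points and isolated one-dimensional orbits, and the radius in \cite{Ir2} depends on the genus. Closest in method is McLean \cite{Mc}, who bounds the genus-zero invariants of any projective variety, with factorial growth in the degree. Like him, we bound normal cones by specialization, mark the preimage of a divisor, and evaluate sections at many marked points.

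A superpotential causes a difficulty that is absent in Gromov--Witten theory: the obstruction sheaf is not naturally a quotient of a negative bundle. We resolve it by using a Chern class in place of a generic pluricanonical section (Lemma~\ref{lem:generic}). To pair this class with non-algebraic insertions, we prove that certain direct images are dual Nakano semipositive (Lemma~\ref{lem:direct}).

In \S\ref{sec:prelim} we define the invariants and reduce Theorems~\ref{thm:main} and~\ref{thm:equiv} to one estimate. In \S\ref{sec:pos} we establish the positivity that we need, and in \S\ref{sec:deg} a B\'ezout inequality over the moduli of curves. The estimate is proved in \S\ref{sec:proof}, and in \S\ref{sec:torus} for torus actions. Theorem~\ref{thm:bundle} is proved in \S\ref{sec:bundle}.

\section{Preliminaries}\label{sec:prelim}

We work over $\C$. We write $\PP(E)$ for the bundle of lines in $E$, and $s(E)=c(E^\vee)^{-1}$.

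\subsection{Targets}

\begin{definition}\label{def:target}
A \emph{Landau--Ginzburg target} consists of:
\begin{itemize}
\item a reductive group $\hat G$ and a surjective character $\chi$, with kernel $G$;
\item a smooth $\hat G$-variety $U$ on which $G$ acts properly, and an affine $\hat G$-invariant morphism $U\to\PP^r$;
\item a function $w$ on $U$ of weight $\chi$ whose critical locus in $\cY=[U/G]$ is proper.
\end{itemize}
\end{definition}

Put $\fY=[U/\hat G]$, and let $\cK\subset\cY$ and $\fK\subset\fY$ be the reduced critical loci. The tangent bundle $T_\cY$ descends to $\fY$. Write $H=\cO(1)$ and $\Lambda=\chi\otimes H^3$.

The coarse space of $\cK$ is affine and proper over $\PP^r$, hence finite over it. So $H$ has a positive metric on $\cK$, and every stabilizer of $\fK$ has Lie algebra $\C$, via $\chi$. This Lie algebra splits any bundle on $\fK$ as $\cG=\bigoplus_{q\in\mathbb Q}\cG_q$. We call the numbers $q$ its \emph{charges}. A metric on $\cG_q|_\cK$ is automatically homogeneous, so it is a metric on $\cG_q\otimes\chi^{-q}$ over $\fK$. Call $\cG$ \emph{positive} if its charges are positive and each $\cG_q\otimes\Lambda^{-q}$ is Nakano positive. For any $\cG$, the bundle $\cG\otimes H^b\otimes\Lambda^c$ is positive for $b,c\gg0$.

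\subsection{Invariants}\label{sec:inv}

Let $\fM$ be the smooth stack of $n$-pointed balanced twisted curves $(\cC,\Sigma)$ of genus $g$, with sections of the marked gerbes. Put $K=\omega_\cC(\Sigma)$. A \emph{stable map} is a representable morphism $u\colon\cC\to\fY$ with an isomorphism $u^*\chi\cong K$, such that the induced map from the coarse curve to $\PP^r$ is stable. Let $M$ be the Deligne--Mumford stack of stable maps of degree $d$. It has evaluation maps to the inertia stack $I\cY$.

Stable maps into $\fK$ are lifts, along a finite gerbe, of twisted stable maps to a rigidification of $\fK$. They therefore form a proper stack \cite{AV}. For such a map and a fixed bundle $\cG$, positivity of $\cG^\vee\otimes H^b\otimes\Lambda^c$ gives:
\begin{equation}\label{eq:slope}
\text{line subbundles of $u^*\cG$ on a normalized component $\cC_v$ have degree }O(\deg\Lambda|_{\cC_v}).
\end{equation}

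An \emph{insertion} is a pair $\phi=(Z,\gamma)$. Here $Z$ is a smooth quasi-projective variety with a proper map to $w^{-1}(0)\subset I\cY$, and $\gamma\in H^\bullet(Z;\C)$. Given $n$ insertions, put
\[
M_{\mathbf Z}=M\times_{(I\cY)^n}\textstyle\prod_iZ_i .
\]
This has the perfect obstruction theory $(R\pi_*u^*T_\cY(-\Sigma))^\vee$ over $\fM\times\prod Z_i$ \cite{BF,We}, and the cosection
\[
\sigma=dw\colon H^1(u^*T_\cY(-\Sigma))\to H^1(\omega_\cC)=\C .
\]
As in \cite{CL}, $\sigma$ is the map on obstructions induced by $u\mapsto w(u)\in\pi_*\omega$. Since the total space of $\pi_*\omega$ is smooth over $\fM$, the cosection vanishes on the intrinsic normal cone $\mathfrak C$. The zero locus $M_0$ of $\sigma$ consists of the maps into $\fK$, and is proper. The localized Gysin map of Kiem--Li \cite{KL1} gives a class $0^!_\sigma[\mathfrak C]\in A_*(M_0)$. Set
\[
\langle\phi_1\psi^{k_1},\dots,\phi_n\psi^{k_n}\rangle_{g,n,\beta}
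=\int_{0^!_\sigma[\mathfrak C]_\beta}\prod_i\psi_i^{k_i}\gamma_i .
\]
Here $\psi_i$ is the cotangent class of the coarse curve, and the curve class $\beta$ selects an open and closed part of $M$. \emph{Ancestor} invariants use instead the classes $\bar\psi_i$ pulled back from $\Mbar_{g,n_0}$ for some $n_0\le n$, with $k_i=0$ for $i>n_0$.

\begin{example}
A smooth projective orbifold has a faithful vector bundle \cite{Kr}. Take its frame bundle for $U$, with $\hat G=GL_k\times\C^\times$ and $w=0$. Taking for $Z$ alterations of the components of $I\cY$ gives all Gromov--Witten invariants. For $U=\C^s$ and $G$ finite, alterations of the components of $w^{-1}(0)\subset I\cY$ give FJRW theory in all sectors, in the form of \cite{KL2,CKL}. For gauged linear sigma models, compact $Z$ give the compact-type insertions of \cite{FJR}. Normalizing factors in the literature are at most exponential in $g+n$, and do not affect our statements.
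\end{example}

\subsection{Torus Actions}\label{sec:T}

An \emph{equivariant} target has in addition a torus $T$ acting on $U$. We require that $T$ commutes with $\hat G$, preserves $w$, and covers a linear action on $\PP^r$. Properness is weakened as follows: there is a $\hat G$-invariant $T$-equivariant map from $U$ to a representation without invariant vectors, such that the part of the critical locus lying over $0$ is proper. We then write $\cK$ for this part.

An insertion is \emph{$T$-fixed} if $Z\to I\cY$ is equivariant for the trivial action on $Z$. In the equivariant theory we take $n\ge1$. A map from a proper connected curve to a vector space is constant, so $M_0$ again consists of maps into $\fK$. The invariants are polynomials on $\operatorname{Lie}T$, and $|\cdot|$ denotes the sum of the absolute values of their coefficients.

\subsection{The Main Estimate}

Fix finitely many insertions $\phi_\alpha$. The descendant potential is
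\[
\cF^g=\sum_{n,\beta}\frac{Q^\beta}{n!}\langle\mathbf t,\dots,\mathbf t\rangle_{g,n,\beta},\qquad\mathbf t=\sum_{k,\alpha}t^\alpha_k\phi_\alpha\psi^k .
\]
The ancestor potential has $n_0$ ancestor and $n-n_0$ primary arguments, with weight $1/(n_0!(n-n_0)!)$. Its primary variables are taken to have modulus less than $\epsilon$. Throughout, we put
\[
N=1+g+n+d+k_1+\dots+k_n .
\]
Constants $C$, and objects called \emph{fixed}, depend only on the target and the $\phi_\alpha$.

\begin{theorem}\label{thm:estimate}
We have
\[
\sum_{d(\beta)=d}\bigl|\langle\phi_{\alpha_1}\psi^{k_1},\dots,\phi_{\alpha_n}\psi^{k_n}\rangle_{g,n,\beta}\bigr|\le C^N\frac{(2g+n)!}{k_1!\cdots k_n!},
\]
and likewise for ancestors. For equivariant targets the bound holds for ancestors, and holds for descendants with the denominator omitted.
\end{theorem}

Theorems~\ref{thm:main} and~\ref{thm:equiv} follow by summing geometric series, because
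\[
(2g+n)!\le3^{2g+n}(2g)!\,n_0!\,(n-n_0)!.
\]

\section{Positivity}\label{sec:pos}

A \emph{model} of an integral Deligne--Mumford stack is a smooth projective variety with a dominant, generically finite rational map to it. We freely pass to models on which given rational maps to proper stacks become morphisms, and we divide integrals by the degree of the model.

\subsection{Nef Bundles}

A class is \emph{positive} if it is a non-negative combination of products of classes $c_k(E)$ and $s_k(E)$ of nef bundles. Positive classes have non-negative degree on effective cycles. For ample bundles this is the theorem of Fulton--Lazarsfeld \cite[Theorem I and \S3c]{FL}, and the nef case follows by perturbation. Write $\alpha\preceq\alpha'$ if $\int(\alpha'-\alpha)P\ge0$ for every positive class $P$ on every model. Such inequalities between positive classes can be multiplied.

\begin{lemma}\label{lem:compare}
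Let $E\to F$ be a generically injective map of nef bundles. Pass to a model on which the saturation $\bar E$ of its image is a subbundle. Then $c(E)c(F/\bar E)\preceq c(F)$ and $s(E)\preceq s(F)$. In particular, if $F=L^{\oplus R}$ for a line bundle $L$, then $c_k(E)$, $s_k(E)$ and $c_k(F/\bar E)$ are all $\preceq2^{R+k}c_1(L)^k$.
\end{lemma}

\begin{proof}
We use MacPherson's graph construction. The universal quotient on the Grassmann bundle of $E\oplus F$ is nef. On the graph of $t$ times the given map it restricts to $F$. As $t\to\infty$ the graph specializes to an effective cycle. One component of this cycle is birational to the base, and on it the universal quotient is $E\oplus F/\bar E$. The other components contribute non-negatively.
\end{proof}

\begin{lemma}\label{lem:psi}
On the space of stable maps to a projective space, $\psi_i+2H_i$ is nef, where $H_i=\mathrm{ev}_i^*H$. Hence $\Lambda=K\otimes H^3$ is nef and relatively ample on the universal curve.
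\end{lemma}

\begin{proof}
Consider a family over a complete curve, and the generic component containing the $i$th marking. If it is contracted then it is a stable curve, so $\deg\psi_i\ge0$. Otherwise let $e\ge1$ be the order of the first non-zero derivative of the map at the marking. Since $\Omega_\PP(2)$ is globally generated, $e\psi_i+2H_i$ is effective. As $H_i$ is nef, $\deg(\psi_i+2H_i)\ge0$. For the last statement, add a marking.
\end{proof}

\subsection{Non-Algebraic Insertions}

Numerical positivity gives no control of pairings with non-algebraic classes, so we also need positive forms. Let $(Y,\omega_Y)$ be a projective K\"ahler manifold. A metric on a bundle is \emph{tame} if it is smooth off a divisor $\{t=0\}$ and is comparable to a smooth metric up to powers of $\sL=-\log|t|\ge2$. A bundle is \emph{almost Nakano} if, for every $\epsilon>0$, it has a tame metric whose curvature plus $\epsilon\omega_Y$ is Nakano semipositive. \emph{Almost dual Nakano} is defined similarly, and this property passes to quotients. A bundle is \emph{good} if, on a model, it has a filtration whose graded pieces are of these two kinds. Nef line bundles are good.

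\begin{lemma}\label{lem:forms}
Good bundles are nef. Let $Y$ map into fixed compact subsets of $Z_1,\dots,Z_n$, and let $A_i$ be a fixed ample class on $Z_i$. If $P$ is a product of Chern classes of good bundles and Segre classes of nef bundles, then
\[
\Bigl|\int_YP\prod_i\gamma_i\Bigr|\le C^n\int_YP\prod_i(1+A_i)^{\dim Z_i}.
\]
\end{lemma}

\begin{proof}
A tame metric on $E$ with curvature bounded below induces on $\cO_{\PP(E^\vee)}(1)$ a quasi-plurisubharmonic weight of size $O(\log\sL)$. Its Lelong numbers vanish, so good bundles are nef by Demailly's regularization theorem \cite{De}. Such a weight also has full Monge--Amp\`ere mass \cite{GZ}. Hence the powers of its curvature, extended by zero, are closed currents in the expected classes \cite{BEGZ}. Apply this on fibre products of projective bundles and polarize. The total Segre and Chern forms are inverse up to signs \cite{Gu}, so all polynomials in the Chern forms of such metrics are integrable and represent the corresponding classes.

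By passing to projective bundles we may assume that $P$ contains only Chern classes of good bundles. The Chern forms of a Nakano or dual Nakano semipositive curvature tensor are, pointwise, sums of forms $\mathrm i^{p^2}\alpha\wedge\bar\alpha$ with $\alpha$ of type $(p,0)$ \cite{Fi}. Such sums are closed under products. So $P$ is a limit, as $\epsilon\to0$, of classes represented by forms $\Theta$ of this kind.

Choose K\"ahler forms $\omega_i\in A_i$, and unitary coframes $\vartheta$ for them at a given point. Then $\prod\gamma_i=\sum c_{IJ}\vartheta_I\wedge\bar\vartheta_J$ with $\sum|c_{IJ}|\le C^n$. By Cauchy--Schwarz,
\[
|\Theta\wedge\vartheta_I\wedge\bar\vartheta_J|\le\max_{I'}|\Theta\wedge\vartheta_{I'}\wedge\bar\vartheta_{I'}|.
\]
The right side is at most the top-degree part of $\Theta\wedge\prod(1+\omega_i)^{\dim Z_i}$. Integrate and let $\epsilon\to0$.
\end{proof}

\subsection{Direct Images}

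Let $\pi\colon\cC\to Y$ be a family of pointed twisted curves. After passing to a model, the components $\cC_v$ of the normalization of $\cC$ are families of twisted curves with smooth connected generic fibre. Write $\omega_v$ for their dualizing sheaves.

\begin{lemma}\label{lem:direct}
{\rm(1)} Suppose that for every $\epsilon>0$ the bundle $\cG$ on $\cC$ has a smooth metric with Nakano curvature at least $-\epsilon\pi^*\omega_Y$. Suppose also that $\cG^\vee$ has no non-zero section on any fibre of any $\cC_v$. Then $\pi_*(\omega(\Sigma')\otimes\cG)$ is good for every set $\Sigma'$ of markings.

{\rm(2)} For a family of stable maps to a projective space, $\pi_*(K^a\otimes H^b)$ is almost dual Nakano if $a\ge5$ and $b\ge3a$.
\end{lemma}

A nef, relatively ample line bundle has metrics as in (1). So, by Lemma~\ref{lem:psi}, part (1) applies to pull-backs of positive bundles on $\fK$.

\begin{proof}
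(1) Taking residues shows that the bundle is an extension of invariant parts of fibres of $\cG$, at markings and nodes, by $\bigoplus_v\pi_*(\omega_v\otimes\cG)$. The former are orthogonal direct summands of fibres of $\cG$, so they are almost Nakano.

For the latter we use \cite[Theorem 1.1]{MT}: in a smooth proper K\"ahler family, the $L^2$ metric on $\pi_*(\omega\otimes\cG)$ is Nakano semipositive if $\cG$ is. This extends to twisted curves by taking invariants on a Galois cover, locally on $Y$. The $L^2$ metric is bounded below by a smooth one, by compactness and base change. On a neck $xy=t$ a section is a bounded multiple of $dx/x$, so its squared norm is $O(\sL)$. Thus the metric is tame.

(2) Call the bundle $E$, and put $L=K^{a-2}\otimes H^b$. Sections vanishing to order two on each branch at the generic special points form the subbundle $E'=\bigoplus_v\pi_*(\omega_v^2\otimes L)$. The quotient $E/E'$ is filtered by line bundles of class $bH$ or $\psi+bH$, which are nef by Lemma~\ref{lem:psi}.

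\emph{Curvature of $E'$.} Choose a metric $e^{-\phi}$ on $L$ with curvature at least $-\epsilon\pi^*\omega_Y$. Adding a local potential from the base, we may compute as though it were semipositive. On each smooth fibre of $\cC_v$, let $e^{-\varphi}$ be the metric on $\omega_v\otimes L$ solving the twisted K\"ahler--Einstein equation $\varphi_{z\bar z}=e^{\varphi-\phi}$. Let $V_i$ be the $\varphi$-horizontal lifts of coordinate vector fields. Put
\[
\mu_i=\bar\partial V_i,\qquad c_{i\bar\jmath}=\partial\bar\partial\varphi(V_i,\bar V_j),\qquad\Box=-\varphi_{z\bar z}^{-1}\partial_z\partial_{\bar z}.
\]
The identity of Schumacher and P\u aun \cite{Sch,Pa} and the curvature formula of Berndtsson \cite[Theorem 1.2]{Be} read
\begin{align*}
(1+\Box)c_{i\bar\jmath}&=\mu_i\bar\mu_j+\partial\bar\partial\phi(V_i,\bar V_j),\\
\langle\Theta_{i\bar\jmath}f,f'\rangle&=\int c_{i\bar\jmath}\,f\bar f'e^{-\varphi}+\langle(1+\Delta')^{-1}\mu_if,\mu_jf'\rangle .
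\end{align*}
Here $\Delta'$ acts on $(0,1)$-forms with values in $\omega_v\otimes L$. Division by the K\"ahler form identifies these isometrically with sections of $L$. Then $\Delta'$ becomes the connection Laplacian, normalized like $\Box$, plus the function $\phi_{z\bar z}/2\varphi_{z\bar z}\ge0$. By Kato's inequality \cite{HSU}, the kernel of $(1+\Delta')^{-1}$ is bounded pointwise by the positive symmetric kernel $\mathsf G$ of $(1+\Box)^{-1}$.

Given sections $f_i$, put $\Phi(x,y)=\sum_i\mu_i(x)\otimes\overline{f_i(y)}$. The two formulas give
\[
\sum_{i,j}\langle\Theta_{i\bar\jmath}f_j,f_i\rangle\ge\iint\mathsf G(x,y)\bigl(|\Phi(x,y)|^2-|\Phi(x,y)||\Phi(y,x)|\bigr)\ge0 .
\]
This is dual Nakano semipositivity. For trivial $L$ it is a known property of the Weil--Petersson metric \cite{LSYY}.

\emph{Tameness.} Write $\varphi=\varphi_0+\varphi_1$, with $\varphi_0$ smooth and fibrewise positive on $\cC_v$. On a neck the measure $e^{\varphi_0-\phi}$ is comparable to $|dx/x|^2$, so the maximum principle gives $\varphi_1\le O(1)$. Now add to $\varphi_0$ a small multiple of the bounded function $-\log|x|\log|y|/\sL^2$, cut off near each node. The fibrewise curvature of the result is at least a constant times $\sL^{-2}e^{\varphi_0-\phi}$. The minimum principle gives $\varphi_1\ge-2\log\sL-O(1)$. Hence, up to constants, the $L^2$ metric lies between $1$ and $\sL^3$ times a smooth metric.

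\emph{The extension.} Let $h'$ be the dual metric on $E'^\vee$. By rescaling the extension classes, choose a smooth metric $h_0$ on $E^\vee$ whose Nakano curvature on a tensor $f$ is at most $\epsilon|f|^2+A_1|f'|^2$, where $f'$ is the image of $f$ in $E'^\vee$. The tame metric $h'+\delta(A_2+\sL)^{-3}h_0$ is induced by the embedding $E^\vee\subset E'^\vee\oplus E^\vee$, and Nakano curvature decreases in subbundles. For $A_2$ large, the factor $(A_2+\sL)^{-3}$ adds at most $\epsilon\omega_Y$ to the curvature. For $\delta$ small, the term containing $A_1$ is at most $\epsilon h'$. So the curvature of this metric is at most $2\epsilon\omega_Y$.
\end{proof}

\section{Degrees over the Moduli of Curves}\label{sec:deg}

Put $q_0=2r+4$ and $\kappa=2g-2+n+q_0d$. Fix integers $\ell$ and $1=p_0\ll p_1\ll p_2$. We consider curves with five groups of markings: $\Sigma$ with $n$ points, $D$ with $q_0d$ points, and $D_\nu$ with $p_\nu\kappa$ points for $\nu=0,1,2$. The total number of markings is $m=O(N)$.

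Let $S$ be the stack of stable twisted curves with these markings and a $\mu_\ell$-torsor $\cR$. We require that $\cR$ is faithful on stabilizers and unramified at $D$, $D_1$, $D_2$, and we choose a point of $\cR$ above each marking. The stack $S$ is smooth and proper, and is flat of degree at most $C^N$ over $\Mbar_{g,m}$ \cite{ACV}. Let $\mathbb L_j$ be the coarse cotangent lines, with classes $\psi'_j$. Put
\[
\bS=\PP\Bigl(\cO\oplus\bigoplus_{j>n}\mathbb L_j^\vee\Bigr)\to S,\qquad h=c_1(\cO(1)).
\]
The class $h$ is nef, and there are tautological maps $a_0\colon\cO\to\cO(h)$ and $a_j\colon\mathbb L_j\to\cO(h)$.

On $\bS$, let $K=\omega(\Sigma)$ and $K'=\omega(\Sigma+D)$ be pulled back from the curve stabilized with respect to $\Sigma+D$. On a family of stable curves, $\omega(\sum b_ix_i)$ with $0\le b_i\le1$ is nef as soon as it is relatively nef \cite[Proposition 2.1]{FS}. Thus $K'$ and $K\otimes K'$ are nef.

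Let $\bS^\circ\subset\bS$ be the open substack where:
\begin{itemize}
\item the curve is stable with respect to $\Sigma+D$;
\item each component $\cC_v$ contains exactly $p_\nu\kappa_v$ points of $D_\nu$, where $\kappa_v=\deg K'|_{\cC_v}$;
\item $a_0$ and all the $a_j$ are non-zero.
\end{itemize}
Over $\bS^\circ$ the bundles $K$, $K'$ and $\cR$ are trivialized at all markings. Forgetting the added data, without stabilizing, gives a smooth representable map $\bS^\circ\to\fM$.

Let $\Psi$ denote $\prod_{i\le n}(\psi_i')^{l_i}$ or $\prod_{i\le n_0}\bar\psi_i^{l_i}$. For an effective cycle $\sX$ on $\bS^\circ\times\A^R$ with $R=O(N)$, take its closure in $\bS\times\PP^R$ and put
\[
\|\sX\|_\Psi=\sum_{a,b}\int_{\overline\sX}\Psi\,h^a\zeta^b,
\]
where $\zeta$ is the hyperplane class. Call $\sX$ \emph{bounded} if $\|\sX\|_\Psi\le C^N(2g+m)!/\prod l_i!$ for all $\Psi$.

\begin{lemma}\label{lem:bezout}
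The stack $\bS^\circ$ is bounded. Boundedness is preserved by each of the following operations, applied to the components of a cycle:
\begin{enumerate}
\item taking the product with $\A^{O(N)}$;
\item taking the reduced zero set of any number of polynomials of fixed degree on $\A^R$;
\item taking the normal cone, with its multiplicities, to the zero scheme of $O(N)$ such polynomials.
\end{enumerate}
\end{lemma}

\begin{proof}
Aggarwal \cite[Proposition 1.2]{Ag} proves that
\[
\int_{\Mbar_{g,m}}\prod_j\psi_j^{l_j}\le\Bigl(\frac32\Bigr)^{m-1}\frac{(6g-5+2m)!!}{24^gg!\prod_j(2l_j+1)!!}\le C^N\frac{(2g+m)!}{\prod_jl_j!}.
\]
A power of $h$ pushes forward to a sum of at most $C^N$ monomials in the $\psi'_j$. Also $\bar\psi_i\preceq\psi'_i$ on $S$, by Lemma~\ref{lem:compare}. So $\bS^\circ$ is bounded.

Operation (1) does not change $\|\cdot\|_\Psi$. A proper intersection with a hypersurface of degree $\delta$ multiplies it by at most $\delta$, because components at infinity contribute non-negatively. By induction on dimension, (2) multiplies it by at most $\delta^{\dim\sX}$. For (3), let $F$ be the tuple of polynomials. The normal cone is the divisor $t=0$ in the closure of $\{(x,t,F(x)/t)\}$, and this closure is a component of $\{F(x)=te\}$.
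\end{proof}

Consider line bundles $L=K^aK'^b\cR^i$ with $1\le a\le b$. The \emph{samples} of a section of $L$ are its values at the markings. For a section of $L(D_1)$ we take instead the polar coefficients at $D_1$.

\begin{lemma}\label{lem:sample}
Let $E$ be the direct sum of a fixed finite list of bundles $\pi_*L$ and $\pi_*L(D_1)$. For $p_2$ large, sampling embeds the total space of $E$ as a bounded substack of $\bS^\circ\times\A^R$.
\end{lemma}

\begin{proof}
Sampling is injective because each component has more points of $D_2$ than the degree of $L(D_1)$. Write $L=K\otimes L'$, where $L'=(KK')^{a-1}K'^{\,b-a+1}\cR^i$. Extend the summands of $E$ over $\bS$ as $\pi_*(\omega(\Sigma')\otimes L')$, formed on the $m$-pointed curve, with $\Sigma'=\Sigma$ or $\Sigma+D_1$. The generic curve is smooth, and $L'$ is nef of positive degree. So these bundles are nef by Lemma~\ref{lem:direct}(1).

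For $j>n$, the fibres of $K$ and $K'$ at the $j$th marking map to $\mathbb L_j$ or are trivial. Using $a_0$ and the $a_j$, sampling therefore extends to a regular map $E\to\cO(eh)^{\oplus R}$ with $e$ fixed. Over a model, the closure of our substack is $\PP(\bar E(-eh)\oplus\cO)$. The class $\zeta^{\rk E+k}$ pushes forward to $c_k(Q)$, where $Q=\cO^{\oplus R}/\bar E(-eh)$ is globally generated. Two applications of Lemma~\ref{lem:compare} give $c_k(Q)\preceq c_k(Q(eh))\preceq2^{R+k}(eh)^k$.
\end{proof}

\section{The Proof of the Main Estimate}\label{sec:proof}

In this section $T$ is trivial. We write each invariant as a sum of integrals over components of a cone, cover these components by a bounded cycle, and compare the integrands with $h$ and $\zeta$.

\subsection{A Formula for the Virtual Class}\label{sec:formula}

Since $U\to\PP^r$ is affine, there is a surjection $\rho^\vee\otimes H^{-b}\to T_\cY$ on $\fY$, with $\rho$ a representation of $\hat G$. We can increase $b$ by replacing $\rho$ with a sum of copies. Choose $b$ and $c\ge5$ such that
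\[
\cG=\rho\otimes H^b\otimes\Lambda^c
\]
is positive on $\fK$. Replace $M_{\mathbf Z}$ by a quasi-compact neighbourhood of $M_0$ on which $H^0(u^*\cG^\vee)=0$. We then have vector bundles of rank $O(N)$:
\[
B=R^1\pi_*u^*\cG^\vee(-\Sigma),\qquad B^\vee=\pi_*(K\otimes u^*\cG),\qquad E_0=\pi_*\Lambda^c .
\]
Let $\mathsf P\subset\PP(E_0)$ be the open set of sections $\eta$ that do not vanish identically on any component of the curve. Put $Q_0=E_0/\cO(-1)$ and $\theta=c_{\rm top}(Q_0)$.

\begin{lemma}\label{lem:generic}
For $c$ large, $\theta$ annihilates $c_1(\cO(1))$ and every cycle supported on $\PP(E_0)\setminus\mathsf P$.
\end{lemma}

\begin{proof}
The space of stable maps to $\PP^r$ has dimension $O(\deg\Lambda)$, and $\pi_*\Lambda^c$ has rank at least $(c-1)\deg\Lambda$. So for $c$ large the Euler class of $\pi_*\Lambda^c$ vanishes, for all $g$, $n$, $d$. This gives the first claim.

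A cycle in the complement of $\mathsf P$ lifts, rationally, to loci where $\eta$ vanishes on a chosen connected subcurve $\cC'$. There $Q_0$ surjects onto $H^0(\cC',\Lambda^c)$. With its attaching nodes marked, $\cC'$ is itself a stable map. So this quotient has zero Euler class, and hence so does $Q_0$.
\end{proof}

As $\theta$ has degree one on fibres, we may compute the virtual class over $\mathsf P$, extend it arbitrarily, cap with $\theta$, and push forward. In doing so we may ignore twists by $\cO(1)$.

Multiplication by $\eta$ gives a map $u^*\cG^\vee\to u^*T_\cY$ that is generically surjective on each component, hence surjective on $H^1$. So over $\mathsf P$ the bundle $B(-1)$ maps smoothly onto the vector bundle stack of the obstruction theory. Pull $[\mathfrak C]$ back to it, and specialize to the normal cone of $\{\sigma=0\}$. The result is a cycle
\[
\textstyle\sum_Wm_W[\mathsf N_W]\qquad\text{in }B\oplus B^\vee,
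\]
lying over $M_0$. It is invariant under scaling of each factor.

If $\mathsf N_W\subset B$, let $W$ be its closure in $\PP(B\oplus\cO)$ over $\PP(E_0)$. Otherwise let $W$ be the closure of its image in the fibre product of $\PP(B\oplus\cO)$ and $\PP(B^\vee)$. Write $\xi$ and $\xi'$ for the hyperplane classes of these two bundles, with $\xi'=0$ in the first case.

Recall the definition of $0^!_\sigma$ \cite[\S2]{KL1}. On a component where $\sigma=0$ it is the usual Gysin map. On any other component one blows up $\{\sigma=0\}$, and intersects minus the exceptional divisor with the zero section of $\ker(B\to\cO(\xi'))$. Therefore our invariant equals
\begin{equation}\label{eq:formula}
\sum_W\pm\,m_W\int_W\theta\,\frac{c(B)}{(1-\xi)(1+\xi')}\prod_i\psi_i^{k_i}\gamma_i .
\end{equation}

By Lemma~\ref{lem:direct}, $B^\vee$ and $Q_0$ are good on $W$, and so $\xi$ is nef. The class $\xi'$ is not nef, and we treat it as follows. Choose homogeneous polynomials on $\chi\otimes\cG|_\fK$ of one degree $e$, with no common zero off the zero section, and with values in line bundles $\chi^{a}\otimes H^{a'}$ with $a\ge5$ and $a'\ge3a$. They exist because the charges are positive, stabilizers are finite modulo $\C^\times$, and $H$ is ample. They embed $\cO(-e\xi')$ as a subbundle of a fixed direct sum $E_1$ of bundles $\pi_*(K^a\otimes H^{a'})$. The quotient $Q_1$ is good, and
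\[
(1-e\xi')^{-1}=c(Q_1)\,c(E_1)^{-1}.
\]
In the first case put $E_1=Q_1=0$. Now write $\psi_i=(\psi_i+2H_i)-2H_i$, expand \eqref{eq:formula}, and apply Lemma~\ref{lem:forms}. The left side of Theorem~\ref{thm:estimate} is at most
\begin{equation}\label{eq:positive}
C^n\sum_Wm_W\int_W\alpha\prod_i(\psi_i+4H_i)^{k_i},
\end{equation}
where
\[
\alpha=\frac{c(Q_0)\,c(B^\vee)\,c(Q_1)\,s(E_1)}{1-\xi}\prod_i(1+A_i)^{\dim Z_i}.
\]
For ancestors, replace $\psi_i+4H_i$ by $\bar\psi_i$.

\subsection{A Bounded Cover of the Cone}

Let $\ell$ be divisible by the orders of all stabilizers of $\cY$. Fix a faithful representation $\rho_0$ of $\hat G$ with trivial determinant. Let $\rho_1$ be the sum of $\dim\rho_0+1$ regular representations of $\mu_\ell$. In the vector bundle
\[
\cE=\Hom(\rho_0,\rho_1)\oplus\Hom(H,\C^2)\oplus\Lambda^c
\]
over $\cY$, let $\tY$ be the open set where the first two components are injective. It has trivial stabilizers. It is affine over the product of the punctured cones over a Grassmannian and over $\PP^r\times\PP^1$. So $\tY$ is a smooth quasi-affine variety.

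The group $\Gamma=\hat G/G\times\C^\times\times\mu_\ell$ acts on $\tY$, the middle factor scaling the first two summands. Choose an equivariant locally closed embedding of $\tY$ in a representation $\bV$. Include among the coordinates the Segre coordinates of $\PP^r\times\PP^1$. These have no common zero. So, multiplying the other coordinates by their powers, we may assume that all coordinates have positive weight for the middle factor. Let $F$ be a tuple of homogeneous generators of the ideal of the closure of $\tY$, and let $\mathcal N$ be the normal bundle of $\tY$.

Over $\bS^\circ$ we twist by the $\Gamma$-torsor $(K,(KK'^2)^{c'},\cR)$. We choose $c'$ large, then $p_1$, then $p_2$. The twist $\bV_\cC$ is a sum of line bundles as in Lemma~\ref{lem:sample}, and $H^1(\bV_\cC(-\Sigma))=0$. A section $\tu$ of $\bV_\cC$ with values in $\tY$ is the same as a map $u\colon\cC\to\fY$ with $u^*\chi\cong K$, together with a section of the twist $\cE_\cC$ of $u^*\cE$ that lies in $\tY$. Its last component is a section $\eta$ of $\Lambda^c$.

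Suppose that $u$ maps into $\fK$ and has degree at most $\kappa_v$ on each component. The bundle $KK'^2$ has degree at least $\kappa_v$ there. By \eqref{eq:slope} and Serre duality, $H^1(\cE_\cC(-\Sigma))=0$, and sections of the first two summands generate the invariant part of every fibre. Since $\cR$ is faithful, each invariant part contains injective maps. At ordinary points the non-injective maps have codimension at least two. So $u$ has a lift $\tu$ with any prescribed $\eta$. Also, by \eqref{eq:slope}, evaluation of $B^\vee$ at $D_1$ is injective.

Fix a union $\Pi\subset\PP^r$ of $q_0$ hyperplanes in general position. Choose it so that the generic curve of every $W$ meets $\Pi$ in $q_0d$ distinct non-special points. Let $W^+$ be the stack of pairs consisting of a general point of $W$ and a point of $\bS^\circ$ above its curve such that $D$ is the preimage of $\Pi$. For such pairs the degree condition above holds.

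Fix also an affine variety $\mathsf J$ that surjects onto the variety of quadruples
\[
y\in\tY|_\cK,\qquad\nu\in T_y\tY,\qquad\tau\in\cG^\vee_y,\qquad\varpi\in\cG_y
\]
such that $\nu$ and $\eta(y)\tau$ have the same image in $T_\cY$. Finally, if $\cR$ has monodromy $\varsigma$ at the $i$th marking, fix a smooth affine variety $\mathsf Z_i$ with a smooth surjection to $Z_i\times_{I\cY}\tY^\varsigma$. Only finitely many such varieties occur.

\begin{lemma}\label{lem:chart}
There are reduced locally closed substacks $\sX_W\subset\bS^\circ\times\A^R$, with rational maps to $W^+$ whose images are dense, such that $\sum_Wm_W[\sX_W]$ is bounded. Their coordinates include points $z_i\in\mathsf Z_i$ for $i\le n$, and points of $\mathsf J$ above $\tu(y_j)$ for $y_j\in D_1$. The corresponding point $(\mathsf b,\mathsf p)\in B\oplus B^\vee$ is given by
\begin{equation}\label{eq:bp}
\mathsf b(f)=\sum_{y_j\in D_1}\langle f(y_j),\tau_j\rangle\quad(f\in B^\vee),\qquad\mathsf p(y_j)=\varpi_j .
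\end{equation}
\end{lemma}

\begin{proof}
Consider the stack over $\bS^\circ$ of sections $\tu\in H^0(\bV_\cC)$ and points $z_i\in\mathsf Z_i$ lying above the values of $\tu$ at $\Sigma$. It is smooth over $\bS^\circ\times\prod\mathsf Z_i$. We carry along a free variable $v\in H^0(\bV_\cC(D_1))$. By Lemmas~\ref{lem:sample} and~\ref{lem:bezout}, the resulting stack is bounded.

The equations $F(\tu(y_j))=0$ for $y_j\in D_2$ are equivalent, as schemes, to $F(\tu)=0$. In their zero scheme take the open part $\widetilde M$ where:
\begin{itemize}
\item $\tu$ has values in $\tY$, and $(u,z,\eta)$ descends to a point of $\mathsf P$;
\item $H^1(\cE_\cC(-\Sigma))=0$, and evaluation of $B^\vee$ at $D_1$ is injective.
\end{itemize}
Then $\widetilde M$ is smooth over the base change of $\mathsf P$ to $\bS^\circ\times\prod\mathsf Z_i$ that matches the values of $\eta$; in particular it is smooth over $\mathsf P$. Its normal cone lies in $H^0(\tu^*\mathcal N(-\Sigma))$. By functoriality of the obstruction theory of sections \cite{BF,We}, this cone is the smooth pull-back of $\mathfrak C$ along
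\[
\delta\colon H^0(\tu^*\mathcal N(-\Sigma))\twoheadrightarrow H^1(\tu^*T_{\tY}(-\Sigma))\cong H^1(u^*T_\cY(-\Sigma)).
\]

Choose sections $g_k$ generating $\cG^\vee$ on $\tY$ such that the functions $dw(\eta g_k)$ are polynomials on $\bV$. Their values at $D_1$ generate the ideal of $\sigma$. Specialize to the normal cone of this ideal. Specialization commutes with smooth pull-back, so we obtain a cycle $\sum m_W[\mathsf C_W]$ with the same multiplicities as before. It is bounded by two applications of Lemma~\ref{lem:bezout}(3). A point $(\tu,z,\mathsf e,\mathsf p)$ lies in $\mathsf C_W$ if and only if $(\mathsf b,\mathsf p)\in\mathsf N_W$ for one, or equivalently every, $\mathsf b\in B$ that maps to $\delta(\mathsf e)$. The point $\mathsf p$ is recorded by the numbers $\langle\mathsf p(y_j),g_k\rangle$.

Adjoin a point of $\mathsf J$ for each $y_j\in D_1$, and define $\sX_W$ by the following conditions:
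\begin{itemize}
\item $v$ vanishes at $\Sigma$, and $dF_{\tu}(v)=\mathsf e$ at the points of $D_2$;
\item the $j$th point of $\mathsf J$ lies above $\tu(y_j)$, $\nu_j$ is the polar coefficient of $v$, and $\varpi_j=\mathsf p(y_j)$;
\item $u$ maps $D$ into $\Pi$.
\end{itemize}
These are polynomial equations of fixed degree, so $\sum m_W[\sX_W]$ is bounded.

The first condition forces $dF_{\tu}(v)=\mathsf e$ on the whole curve. So $\delta(\mathsf e)$ is, up to sign, the class of the polar parts $\nu_j$. This is the image of the element $\mathsf b$ in \eqref{eq:bp}. Hence $(\mathsf b,\mathsf p)\in\mathsf N_W$.

Conversely, take a point of $W^+$. Choose a lift $\tu$ and points $z_i$. Represent $\mathsf b$ by vectors $\tau_j$, which is possible since evaluation of $B^\vee$ is injective. Lift the images of $\eta(y_j)\tau_j$ to vectors $\nu_j$ tangent to $\tY$. Choose $v\in H^0(\bV_\cC(D_1-\Sigma))$ with these polar parts. Then $\mathsf e=dF_{\tu}(v)$ has no poles, and we obtain a point of $\sX_W$.
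\end{proof}

\subsection{Bounding the Integrand}

Let $Y$ be a model of a component of $\sX_W$ that dominates a component of $W^+$. Put $\hh=h+\zeta$.

\begin{lemma}\label{lem:control}
There is a fixed $a$ such that on $Y$:
\begin{enumerate}
\item each of $B^\vee$, $E_1$, $Q_0$, $Q_1$ has a generically injective map to $\cO(a\hh)^{\oplus O(N)}$;
\item the classes $a\hh-\xi$, $a\hh-A_i$, $a\hh-H_i$ and $\psi_i'-\psi_i$ are effective.
\end{enumerate}
\end{lemma}

\begin{proof}
We first compare the two families of curves over $Y$. We may assume that the generic map to $\PP^r$, with all $m$ markings, extends to a family of stable maps with domain $\cC^\#$. Consider a non-contracted component of a fibre. Each hyperplane of $\Pi$ either contains its image, or meets it only at markings and nodes. So each passes through the image of a special point. At most $r$ of them pass through any one point, and $q_0>2r$. Thus the component has at least three special points.

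It follows that $\cC^\#$ is the stable curve given by $Y\to\bS$. Forgetting markings maps it to the coarse curve given by $Y\to M_0$. Pulling back differentials shows that $\psi_i'-\psi_i$ is effective. It also gives regular maps $K|_{y_j}\to\mathbb L_j\to\cO(h)$ for $y_j\in D_1$, where $K$ is taken on the curve over $M_0$.

Put $\Xi=(1+|x|)/\|a_0\|$, where $x\in\A^R$ is the coordinate. A rational map of bundles on $Y$ whose norm is $O(\Xi^a)$ becomes regular after twisting by $\cO(a\hh)$. Only the exponent matters here, not the implied constant.

Let $\cG'$ be a fixed bundle on $\fK$ with positive charges. A fixed section of $\cG'^\vee$ over $\mathsf J$ has polynomial growth, because $\mathsf J$ is affine and $\cK$ is proper. Pairing with it at $y_j$ defines a linear form on $\pi_*u^*\cG'$. This uses a positive power of the trivialization $K|_{y_j}\to\C$, which has norm $O(\Xi)$ by the previous paragraphs. So the linear form has norm $O(\Xi^a)$ with $a$ fixed. Let the section run over generators of $\cG'^\vee$, and $y_j$ over $D_1$. By \eqref{eq:slope} we obtain a generically injective map
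\[
(f_k)\colon\pi_*u^*\cG'\to\cO(a\hh)^{\oplus O(N)}.
\]
This applies to $B^\vee$, $E_0$ and $E_1$.

The kernel of $E_0\to Q_0$ is spanned by $\eta$, and that of $E_1\to Q_1$ by the chosen polynomials in $\mathsf p$. Call this generator $\mathsf s$. Each $f_k(\mathsf s)$ is a fixed regular function on one copy of $\mathsf J$, so it is $O(\Xi^a)$. If $f_1(\mathsf s)\ne0$, the forms $f_1(\mathsf s)f_k-f_k(\mathsf s)f_1$ give the required map on the quotient.

By \eqref{eq:bp}, the rational section $(\mathsf b,1)$ of $\cO(-\xi)$ has norm $O(\Xi^a)$. So $a\hh-\xi$ is effective. Finally, $\cO(-A_i)$ and $\cO(-H_i)$ are generated on the affine variety $\mathsf Z_i$ by sections of polynomial growth.
\end{proof}

\subsection{Completion of the Proof}

For each component of $W^+$, choose a component of $\sX_W$ that dominates it, say with relative dimension $e'$. On it consider the product of nef classes
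\[
\Omega=\zeta^{e'}\,h^{m-n}\prod_{y_j\in D_0\cup D_1\cup D_2}c_1(K'|_{y_j}).
\]
Each factor is $\preceq\hh$. We bound from below the total degree of $\Omega$ on a general fibre over $W$.

The factor $\zeta^{e'}$ has degree at least one on the fibres over $W^+$. The factor $h^{m-n}$ has degree one on the fibres of $\bS\to S$. There are $(q_0d)!$ orderings of $D$. A torsor $\cR$ exists for every position of the points: choose faithful monodromies at $\Sigma$ and at the nodes, and correct their sum on each component at a point of $D_0$. Summing over the distributions of the remaining points among the components, we find that the total degree is at least
\[
(q_0d)!\prod_{\nu=0}^2\Bigl((p_\nu\kappa)!\prod_v\frac{\kappa_v^{\,p_\nu\kappa_v}}{(p_\nu\kappa_v)!}\Bigr)
\ge(q_0d)!\prod_{\nu=0}^2\frac{(p_\nu\kappa)!}{p_\nu^{\,p_\nu\kappa}}\ge C^{-N}(m-n)! .
\]

Multiply the integrand of \eqref{eq:positive} by $\Omega$ and integrate over the chosen components. By Lemmas~\ref{lem:control} and~\ref{lem:compare}, we have $\alpha\preceq C^N\sum_j\hh^j$. Since $H_i^{r+1}=0$, the same lemmas give
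\[
(\psi_i+4H_i)^{k_i}\preceq\sum_{j\le r}\binom{k_i}{j}(4a\hh)^j(\psi'_i)^{k_i-j}.
\]
For $j\le r$ we have $1/(k_i-j)!\le r!\,2^{k_i}/k_i!$. For ancestors we simply take $\Psi=\prod\bar\psi_i^{k_i}$. Since $\sum m_W[\sX_W]$ is bounded, \eqref{eq:positive} is at most
\[
\frac{C^N}{(m-n)!}\cdot\frac{(2g+m)!}{\prod k_i!}\le2^{2g+m}C^N\frac{(2g+n)!}{\prod k_i!}.
\]
This proves Theorem~\ref{thm:estimate} for trivial $T$, and hence Theorem~\ref{thm:main}.\qed

\section{The Equivariant Case}\label{sec:torus}

\subsection{The Proof of Theorem~\ref{thm:equiv}}

We prove the equivariant part of Theorem~\ref{thm:estimate} in three steps.

\subsection*{Step 1: The generic section}
Equivariant Euler classes do not vanish for reasons of dimension, so Lemma~\ref{lem:generic} must be modified. Take $c$ even. Throughout \S\ref{sec:proof}, replace $\Lambda^c$ by $\Lambda^c\otimes\mathsf R$. Here $\mathsf R$ is the sum of $c$ copies of each character $-3c(\lambda+\lambda')/2$, where $\lambda$ and $\lambda'$ run over the weights of $H$ at fixed points of $\PP^r$.

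A fixed stable map to $\PP^r$ has two kinds of components. One that maps into the fixed locus contributes $O(\deg\Lambda)$ to the dimension of the space of fixed maps. It carries at least $c\deg\Lambda$ independent invariant sections of $\Lambda^c\otimes\mathsf R$ vanishing at its nodes. One that covers an orbit closure contributes $O(1)$ to the dimension. It carries at least $c$ such sections, given by the monomial of weight $3c(\lambda+\lambda')/2$, where $\lambda$ and $\lambda'$ belong to its two ends.

So for $c$ large, the invariant part of $\pi_*(\Lambda^c\otimes\mathsf R)$ has rank greater than the dimension on every fixed component. Its equivariant Euler class is therefore torsion over $H^\bullet_T(\mathrm{pt})$, by localization. Thus Lemma~\ref{lem:generic} holds modulo torsion, which suffices for integrals. The other choices in \S\ref{sec:formula} can be made equivariantly, and each $W$ is invariant. Hence \eqref{eq:formula} holds equivariantly.

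\subsection*{Step 2: Positivity}
The invariant is a homogeneous polynomial of degree $j=O(N)$, so it has at most $C^N$ coefficients. Put $\bB=(\PP^j)^{\dim T}$, and let $W_\bB\to\bB$ be the bundle with fibre $W$ associated to the tautological $T$-torsor. Each coefficient is given by \eqref{eq:formula} on $W_\bB$, with an extra monomial in the hyperplane classes $\lambda_k$ of $\bB$.

Linearize $H$ so that it is very ample on $\PP^r_\bB$. Then Lemmas~\ref{lem:psi} and~\ref{lem:direct}(2) apply over $W_\bB$. Choose metrics on $\cK$ invariant under the compact torus. On $\cK_\bB$ the curvature of such a metric is the sum of its vertical curvature and of the Fubini--Study forms multiplied by moment endomorphisms. These endomorphisms do not depend on $j$.

So, after tensoring by one fixed character of $T$, the bundles $B^\vee$, $E_1$, $Q_0$, $Q_1$ and $\cO(\xi)$ are good on $W_\bB$. Their untwisted classes are recovered by binomial expansions in the $\lambda_k$, with coefficients of total size at most $C^N$. We obtain \eqref{eq:positive} on $W_\bB$ for the twisted bundles, with a factor $C^N$ and additional monomials in the $\lambda_k$.

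\subsection*{Step 3: Comparison}
We claim that on each of $B$, $E_0$, $E_1$ and the cotangent lines over $M_0$, an element $t\in T$ acts with norm $O(\|t\|^a)$. Here $a$ is fixed and $\|t\|=\prod\max(|t_k|,|t_k|^{-1})$.

The weights of these bundles at fixed points lie in a fixed bounded set. Indeed, cotangent weights are zero or are weights of $\PP^r$ divided by covering degrees. Weights of sections on a moving component lie between the weights of the fibres at its two ends. Now consider one factor $\C^\times\subset T$. Near its fixed locus, the element $2$ acts with norm at most $2^a$. Any forward orbit of this element spends a bounded number of steps away from the fixed locus, because a moment map changes monotonically, and by a definite amount at each such step. The same holds for $1/2$, and the claim follows.

Trivialize the torsor over the standard affine chart $\A'\subset\bB$. Then $W_\bB$ is birational to $W\times\A'$, and we replace $\sX_W$ by $\sX_W\times\A'$, which preserves boundedness. By the claim, the identification of each bundle on $W_\bB$ with its counterpart on $W$ has norm $O(\Xi^a)$ in both directions. So Lemma~\ref{lem:control} remains true, except that $\psi_i'-\psi_i$ is replaced by $\psi'_i+a\hh-\psi_i$. Also $\lambda_k\preceq\hh$.

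The rest of \S\ref{sec:proof} is unchanged for ancestors. For descendants, all powers of $\psi_i'$ up to the $k_i$th now occur, so we lose only the denominator.\qed

\subsection{The Proof of Corollary~\ref{cor:equiv}}

Choose an equivariant closed embedding $X\subset\PP^r\times V$, with $V$ a representation, and take $w=0$. The image of $X$ meets $V^T$ in the image of $X^T$, which is finite. So the fibre of $X\to V/V^T$ over $0$ is proper, and $X$ is an equivariant target.

By localization, every equivariant class is a combination of $T$-fixed insertions. The coefficients are rational functions with poles along finitely many hyperplanes. Invariants with $n=0$ reduce to $n=1$ by the dilaton or divisor equation. So Theorem~\ref{thm:estimate} applies off these hyperplanes. If $X$ is projective, the invariants are polynomials, and the maximum principle extends the bounds across the hyperplanes.\qed

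\section{Vector Bundles over Projective Orbifolds}\label{sec:bundle}

We prove Theorem~\ref{thm:bundle}. As above we may assume that $n\ge1$. The twisting class is $\sum_k\lambda^{\pm R-k}c_k(\pm R\pi_*u^*F)$, where the rank $R$ and the relevant values of $k$ are $O(N)$. We may replace $u^*F$ by $u^*F(-\Sigma)$, since the difference is absorbed into the insertions.

In $K$-theory $(1-H^{-1})^{r+1}=0$. So $F$ is a fixed integral combination of bundles $\cG^\vee=F\otimes H^{-b}$ with $\cG$ Nakano positive. By Serre duality, the total Chern class in question is, up to signs, a product of a fixed number of classes $c(E)$ and $s(E)$ with $E=\pi_*(K\otimes u^*\cG)$.

We check that $E$ is good. Sections of the seminegative bundle $u^*\cG^\vee$ on a compact curve are parallel, and they vanish on non-contracted components. In particular $H^0(u^*\cG^\vee(-\Sigma))=0$, so $E$ is a vector bundle. On a contracted family $\cC_v$, the sections of $u^*\cG^\vee$ are the invariants of the monodromy group, so they have constant rank. Thus each $\pi_*(\omega_v\otimes u^*\cG)$ is a bundle commuting with base change. The proof of Lemma~\ref{lem:direct}(1) shows that it is almost Nakano. The quotient of $E$ by these bundles is the kernel of
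\[
\bigoplus_x(u^*\cG)_x^{\rm inv}\longrightarrow\bigoplus_vR^1\pi_*(\omega_v\otimes u^*\cG),
\]
where $x$ runs over markings and generic nodes. In orbifold charts this map is given by averaging over monodromy groups, so it is parallel. Its kernel is therefore an orthogonal direct summand of a Nakano semipositive bundle. Hence $E$ is good.

The bundle $\chi\otimes\cG$ has charge one, so the proof of Lemma~\ref{lem:control}(1) applies to $E$. We may therefore include the classes $c(E)$ and $s(E)$ in the class $\alpha$ of \eqref{eq:positive}. The proof of Theorem~\ref{thm:estimate} then goes through unchanged.\qed

\end{document}
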